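\documentclass[oneside,english]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A global Beltrami Theorem in Finsler geometry]{A global Beltrami Theorem for reversible Finsler metrics of scalar flag curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a complete reversible Finsler metric in dimension at least three, with vanishing projective Weyl tensor and one pair of conjugate points, has the same geodesics as a Riemannian metric of constant positive curvature. Hence the reversible Finsler metrics of scalar flag curvature on a sphere are exactly the regular solutions of Hilbert's fourth problem. It suffices that the geodesics be reversible, and this answers a question of Bryant on Finsler spheres of constant curvature. The proof constructs a K\"ahler metric on a compact twistor space. The result has no local version. It also fails without reversibility: on every sphere of dimension at least three we construct Finsler metrics of scalar flag curvature that are not projectively related to any Finsler metric of constant flag curvature.
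\end{abstract}

\maketitle

\section{Introduction}

By theorems of Beltrami and Weyl, three properties of a Riemannian metric in dimension $n\geq 3$ are equivalent: the projective Weyl tensor vanishes, the sectional curvature is constant, and the geodesics are straight lines in suitable local coordinates.

For Finsler metrics these are three different properties. The vanishing of the Weyl tensor means only that the flag curvature is scalar. It does not imply projective flatness, even when the curvature is constant, \cite{BS02}. Bucataru and Cre\c tu \cite[Theorem 5.2]{BC20} determined which projective deformations of a metric of constant curvature again have constant curvature. This leaves the question whether a projective class with vanishing Weyl tensor contains a metric of constant curvature at all. Our main result is the following global Beltrami Theorem (Theorem \ref{thm:main}):

\emph{Let $F$ be a complete Finsler metric with reversible geodesics and with a pair of conjugate points, in dimension $n\geq 3$. Then $F$ has scalar flag curvature if and only if it is projectively related to a Riemannian metric of constant curvature $1$.}

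Conjugate points exist for every metric on a closed manifold with finite fundamental group. They also exist for a complete reversible metric whose scalar flag curvature is non-negative and not identically zero. In these cases the theorem reduces the classification of reversible metrics of scalar flag curvature to Hilbert's fourth problem on the sphere, which was solved by Busemann, Pogorelov and Szab\'o, \cite{P79, Sz86}. Without reversibility, even a much weaker conclusion is false (Theorem \ref{thm:counter}):

\emph{For every $n\geq 3$ there are Finsler metrics of scalar flag curvature on $\Sph^n$ that are not projectively related to any Finsler metric of constant flag curvature.}

Earlier global results assume that the curvature is negative or constant. Closed manifolds of constant non-positive curvature were described by Akbar-Zadeh \cite{AZ88}. Mo and Shen \cite{MS05} proved that a metric of negative scalar flag curvature on a closed manifold of dimension $n\geq 3$ is a Randers metric, hence Riemannian if it is reversible. Reversible metrics of constant positive curvature on spheres are Riemannian, by Bryant \cite{Br06} for $n=2$ and by Kim and Min \cite{KM09} in general. Bryant also proved that a metric of constant curvature on $\Sph^2$ with reversible geodesics is projectively flat, and he left the corresponding question for $n\geq 3$ open. Corollary \ref{cor:bryant} answers it. We do not treat metrics without conjugate points here.

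The proof uses a compact complex manifold obtained by attaching a holomorphic disc to each geodesic. This construction is due to LeBrun and Mason, \cite{LM02, LM07}, in dimensions two and three, and it was extended to higher dimensions by Lam \cite{Lam23}. The underlying structure on the space of geodesics was studied by Grossman \cite{G00} and, for constant curvature, by Bryant \cite{Br02}. For $n\geq 3$ the difficulty is to recognise the complex manifold. The rigidity results of \cite{LM07, Lam23} concern structures close to the flat one, and global rigidity is proposed in \cite{LM07} as an analogue of the Blaschke conjecture. Our main step is Theorem \ref{thm:kahler}, which shows that the convexity of the Finsler metric makes this manifold K\"ahler. It can then be identified with $\CP^n$, with no smallness assumption, by the theorem of Kobayashi and Ochiai \cite{KO73}.

\section{A geometric setting for metrics of scalar flag curvature}

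Throughout, $M$ is a connected smooth manifold of dimension $n\geq 3$ and $T_0M$ is its slit tangent bundle, with Liouville vector field $\mathcal C$ and tangent structure $J$. A Finsler metric $F$ is positive, smooth and positively $1$-homogeneous on $T_0M$, and the fibre Hessian $g$ of $F^2/2$ is positive definite. Complete means forward complete. We refer to \cite{BCS00, Sh01} for the facts recalled in this section.

Let $S$ be the geodesic spray of $F$. A positively $1$-homogeneous function $\beta\in C^\infty(T_0M)$ is a \emph{Hamel function} if
\[
\delta_S\beta=i_S\,dd_J\beta=0.
\]
Two Finsler metrics $F$ and $\widetilde F$ are \emph{projectively related} if they have the same oriented geodesics up to parametrisation. This happens exactly when $\delta_S\widetilde F=0$, and then $\widetilde S=S-2P\mathcal C$, with $P=S\widetilde F/2\widetilde F$.

The metric $F$ has \emph{scalar flag curvature} $\kappa\in C^\infty(T_0M)$ if its Jacobi endomorphism is
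\[
\Phi=\kappa\left(F^2J-Fd_JF\otimes\mathcal C\right).
\]
This is equivalent to the vanishing of the projective Weyl tensor, \cite[Theorem 26.1]{M86}, and so it is a projectively invariant condition.

We write $\pr:\Sigma\to M$ for the bundle of unit vectors and $\phi_t$ for the geodesic flow. The Hilbert form $\lambda=d_JF$ is a contact form on $\Sigma$, with Reeb vector field $S$. Let $\gamma$ be a unit speed geodesic. The formula $Y(t)=d\pr(d\phi_t\xi)$ identifies the vectors $\xi\in\ker\lambda$ at $\gamma'(0)$ with the normal Jacobi fields along $\gamma$. These are the solutions of $\nabla^2Y+\Phi Y=0$ that are $g_{\gamma'}$-orthogonal to $\gamma'$. The covariant derivative $\nabla$ along $\gamma$ preserves $g_{\gamma'}$, and
\begin{equation}\label{dlambda}
d\lambda(\xi_1,\xi_2)=g_{\gamma'}(\nabla Y_1,Y_2)-g_{\gamma'}(Y_1,\nabla Y_2).
\end{equation}
Suppose that the flag curvature is scalar, and let $e_1,\dots,e_{n-1}$ be a parallel orthonormal frame of normal fields. The normal Jacobi fields are then the sums $\sum j_ae_a$ whose coefficients solve the single equation
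\begin{equation}\label{jacobi}
j''+\kappa(\gamma'(t))\,j=0.
\end{equation}
Two points of $\gamma$ are conjugate if a non-zero solution of \eqref{jacobi} vanishes at both. A \emph{projective parameter} along $\gamma$ is a quotient of two independent solutions.

\begin{lem}\label{lem:param}
Projectively related metrics of scalar flag curvature have the same conjugate points and the same projective parameters.
\end{lem}

\begin{proof}
The transformation rule for the trace of $\Phi$, see the proof of \cite[Lemma 5.1]{BC20}, reads $\widetilde\kappa\widetilde F^2=\kappa F^2+P^2-SP$. Along a unit speed geodesic of $F$ put $f=\widetilde F(\gamma')$ and $d\tilde t=f\,dt$, so that $P=f'/2f$. If $j$ solves \eqref{jacobi}, then
\[
\frac{d^2}{d\tilde t^{\,2}}\left(f^{1/2}j\right)=f^{-3/2}\left(j''+(P'-P^2)j\right)=-\widetilde\kappa f^{1/2}j.
\]
Thus the solutions of the two equations differ by a common positive factor.
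\end{proof}

\begin{defn}
A Finsler metric is \emph{reversible} if $F(x,-y)=F(x,y)$. It is \emph{geodesically reversible} if it is projectively related to its reverse $F(x,-y)$.
\end{defn}

\begin{lem}\label{lem:sym}
A complete geodesically reversible Finsler metric is projectively related to a complete reversible one.
\end{lem}

\begin{proof}
The sum $F(x,y)+F(x,-y)$ is a reversible Finsler metric. It is projectively related to $F$ because the Hamel equation is linear. Its closed balls lie in closed forward balls of $F$, so they are compact.
\end{proof}

\section{Conjugate points and the manifold of geodesics}

We first show that one pair of conjugate points forces all geodesics to refocus. For constant curvature this is well known, and the covering argument at the end of the proof is the one used in that case, \cite{Sh96, Br06, BFIMZ21}.

\begin{prop}\label{prop:refocus}
Let $F$ be a complete reversible metric of scalar flag curvature on a simply connected manifold $M$, with a pair of conjugate points. After multiplying $F$ by a constant, the following statements hold.
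\begin{itemize}
\item[i)] Along every geodesic, the zeros of each non-zero solution of \eqref{jacobi} form a coset of $\pi\Z$.
\item[ii)] There is an isometric involution $\psi$ such that $\gamma(t+\pi)=\psi(\gamma(t))$ for every unit speed geodesic.
\item[iii)] The manifold $M$ is homeomorphic to $\Sph^n$, and every unit speed geodesic is injective on $[0,\pi]$.
\end{itemize}
\end{prop}

\begin{proof}
For $v\in\Sigma$, let $j_v$ be the solution of \eqref{jacobi} along the geodesic with initial velocity $v$ such that $j_v(0)=0$ and $j_v'(0)=1$. Let $\ell(v)\in(0,\infty]$ be its first positive zero. Zeros are simple, so the set $\{\ell<\infty\}$ is open and $\ell$ is smooth on it.

Suppose that this set meets the fibre $\Sigma_p$. On the intersection define
\[
\Lambda(v)=\phi_{\ell(v)}(v),\qquad f=\pr\circ\Lambda.
\]
A non-zero vector $\xi\in T_v\Sigma_p$ corresponds to a Jacobi field $j_ve$, with $e$ parallel, which vanishes at $\ell(v)$. Hence $d\phi_{\ell(v)}\xi$ is a non-zero vertical vector. It follows that $\Lambda$ is an immersion and that
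\[
df(\xi)=d\ell(\xi)\,\Lambda(v).
\]
If $d\ell\neq0$ on an open subset of $\Sigma_p$, then $f$ has rank one there. Locally its image is an embedded curve, and $\Lambda$ takes values in the set of unit tangent vectors of this curve. This is impossible, since $\Lambda$ has rank $n-1\geq2$. Therefore $\ell$ and $f$ are locally constant.

For finite $c$, the set $\{\ell=c\}$ is thus open in $\Sigma_p$. It is also closed: a limit point $v$ satisfies $j_v(c)=0$, so $\ell$ is finite and continuous at $v$. Hence all geodesics from $p$ reach their first conjugate point at the same time $\ell(p)$ and at the same point $\psi(p)$. We say that $p$ refocuses.

By hypothesis, some point $p$ refocuses. Reversing the geodesics, we see that $\psi(p)$ refocuses at $p$. So each $j_v$ with $v\in\Sigma_p$ has arbitrarily large zeros. Every point of $M$ lies on a geodesic from $p$, and by Sturm's separation theorem it has a conjugate point further along this geodesic. Therefore all points refocus, the maps $\ell:M\to\R$ and $\psi:M\to M$ are smooth, and $\psi^2=\operatorname{Id}$.

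Differentiating the identity $\psi(\gamma(t))=\gamma(t+\ell(\gamma(t)))$ gives
\[
F(d\psi(v))=|1+d\ell(v)|,\qquad v\in\Sigma.
\]
The left hand side is even in $v$, so $d\ell=0$. We normalise $\ell=\pi$ and obtain i) and ii).

Let $B\subset T_pM$ be the closed ball of radius $\pi$. The exponential map induces a continuous map from the sphere $B/\partial B$ to $M$. By i), it is a local homeomorphism on the interior of $B$. It is also a local homeomorphism at the remaining point, because
\[
\exp_p(tv)=\exp_{\psi(p)}\bigl(-(\pi-t)\,d\psi(v)\bigr),\qquad v\in\Sigma_p.
\]
By compactness it is a covering, and hence a homeomorphism. This proves iii).
\end{proof}

By iii), the involution $\psi$ has no fixed points. We consider the closed Finsler manifold
\[
N=M/\psi,
\]
and from now on $\pr:\Sigma\to N$ is its bundle of unit vectors. All geodesics of $N$ are embedded circles of length $\pi$, and each of them generates $H_1(N,\Z)=\Z_2$. The group $H_2(N,\Z)$ is finite, since $N$ is finitely covered by a sphere of dimension at least three.

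The geodesic flow is a free action of $\R/\pi\Z$ on $\Sigma$. The quotient $Q$ is the manifold of oriented geodesics. It is compact and connected, and its tangent spaces are the spaces of normal Jacobi fields. We denote by $\omega$ the symplectic form on $Q$ whose pull-back to $\Sigma$ is $-d\lambda$.

\section{The twistor space}

In this section we embed $N$ in a compact complex manifold, following the method of \cite{LM02, LM07, Lam23}. We give complete proofs, since we need precise information on the behaviour of the complex structure near $N$.

Over a small open set $U\subset Q$, a section of $\Sigma\to Q$ gives unit speed parametrisations $\gamma_q$, $q\in U$. We choose, smoothly in $q$, parallel orthonormal normal frames $e_a$ along $\gamma_q$ and solutions $j_0,j_1$ of \eqref{jacobi} with $j_0j_1'-j_1j_0'=1$. By Proposition \ref{prop:refocus}, the projective parameter
\[
\tau=j_1/j_0:\R/\pi\Z\to\RP^1
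\]
is an orientation preserving diffeomorphism. Other choices change $\tau$ by a M\"obius transformation that depends smoothly on $q$. So $\Sigma\to Q$ is an $\RP^1$-bundle with structure group $PSL(2,\R)$.

Let $D\to Q$ be the associated bundle whose fibre is the closed disc $\{\Im\tau\geq0\}\cup\{\infty\}$. It is a compact manifold with boundary $\Sigma$. We write $\tau=u+is$. Near any given point of $D$ we may assume that $\tau$ is finite.

Let $A_a$ and $B_a$ be the vector fields on $U$ that correspond to the Jacobi fields $j_1e_a$ and $j_0e_a$. They form a frame, and we denote the dual coframe by $A^a,B^a$. By \eqref{dlambda},
\begin{equation}\label{omegaAB}
\omega(A_a,A_b)=\omega(B_a,B_b)=0,\qquad \omega(A_a,B_b)=-\delta_{ab}.
\end{equation}
The Jacobi fields that vanish at the point with real parameter $\tau$ are spanned by $(j_1-\tau j_0)e_a$. Therefore, in the coordinates $(q,\tau)$, the vertical distribution $\ker d\pr$ of $\Sigma$ is spanned by vector fields
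\begin{equation}\label{La}
L_a=A_a-\tau B_a+f_a(q,\tau)\frac{\partial}{\partial\tau},\qquad a=1,\dots,n-1.
\end{equation}

\begin{lem}\label{lem:cx}
The functions $f_a$ are polynomials in $\tau$, so that \eqref{La} defines complex vector fields on $D$. The fields $L_a$ and $\partial/\partial\bar\tau$ span the $(0,1)$-vectors of a complex structure on $D\setminus\Sigma$, which does not depend on the choices made. The pull-back of $\omega$ is a closed semi-positive $(1,1)$-form, whose kernel is the tangent space to the fibres of $D\to Q$.
\end{lem}

\begin{proof}
Let $K_{ab}=[A_a-\tau B_a,A_b-\tau B_b]$, computed on $U$ for fixed $\tau$. For real $\tau$,
\[
[L_a,L_b]\equiv K_{ab}-f_aB_b+f_bB_a \mod \partial/\partial\tau.
\]
The vertical distribution is integrable, and it is annihilated by the forms $B^c+\tau A^c$. Since $n\geq3$, for each $a$ we can choose $b\neq a$, and we find
\[
f_a=(B^b+\tau A^b)(K_{ab}).
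\]
This is a polynomial of degree at most three. The identities
\[
[L_a,L_b]=\sum_cA^c(K_{ab})L_c
\]
hold for real $\tau$ and are polynomial in $\tau$, so they hold for complex $\tau$. Also $[L_a,\partial/\partial\bar\tau]=0$. For $s>0$, the fields $L_a$, $\partial/\partial\bar\tau$ and their conjugates are linearly independent. The Newlander--Nirenberg theorem now gives a complex structure.

Modulo $\partial/\partial\bar\tau$, the span of the fields $L_a$ depends holomorphically on $\tau$, and this property is preserved by our changes of trivialisation. For real $\tau$ the span is the complexified vertical distribution. By the identity theorem, it does not depend on the choices.

Finally, \eqref{omegaAB} gives $\omega(L_a,L_b)=0$ and $i\,\omega(L_a,\overline{L_b})=2s\,\delta_{ab}$. This proves the last statement.
\end{proof}

We call a smooth function or form on $D$ \emph{flat} if it vanishes to infinite order along $\Sigma$. The coefficients of the coframe dual to $L_a,\partial/\partial\bar\tau,\overline{L_a},\partial/\partial\tau$ are smooth functions divided by $s$. Hence the decomposition of forms into types preserves flatness. Moreover, a $1$-form has flat $(0,1)$-part if its values on $L_a$ and $\partial/\partial\bar\tau$ are flat.

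Let $h$ be a smooth function on an open subset of $\Sigma$. An extension $\widehat h$ into $D$ is \emph{almost holomorphic} if $\partial\widehat h/\partial\bar\tau$ is flat. This means that its Taylor series along $\Sigma$ is
\[
\sum_{k\geq0}\frac{(is)^k}{k!}\frac{\partial^kh}{\partial u^k}.
\]
Such an extension exists, by Borel's lemma and a partition of unity, and it is unique up to a flat function. Since $L_a$ commutes with $\partial/\partial\bar\tau$, we have that
\begin{equation}\label{ah}
L_a\widehat h\ \text{ is an almost holomorphic extension of }\ L_ah.
\end{equation}

\begin{defn}
The \emph{twistor space} $Z$ is the compact Hausdorff space obtained from $D$ by collapsing each fibre of $\pr:\Sigma\to N$ to a point. We denote by $b:D\to Z$ the quotient map. Thus $Z=(D\setminus\Sigma)\cup N$.
\end{defn}

\begin{prop}\label{prop:Z}
The complex structure of $D\setminus\Sigma$ extends to $Z$. The map $b$ is smooth, and $N$ is a smoothly embedded totally real submanifold. Flat forms on $D$ define smooth forms on $Z$ that vanish to infinite order along $N$.
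\end{prop}

\begin{proof}
Let $x:O\to\R^n$ be a chart of $N$ and let $z=(z^1,\dots,z^n)$ be an almost holomorphic extension of $x\circ\pr$. On $\Sigma$ we have $L_a(x\circ\pr)=0$. By \eqref{ah}, the forms $(dz^k)^{0,1}$ are flat.

At a point $v\in\Sigma$ we have $\Im z=0$, and $\partial(\Im z)/\partial s=\partial(x\circ\pr)/\partial u$ is a positive multiple of $dx(v)$. If $r$ is a defining function for the boundary of $D$, then $\Im z=rw$, with $w$ smooth and non-zero near $\Sigma$. The map
\[
\left(\Re z,\ w/|w|,\ r|w|\right)
\]
restricts to a diffeomorphism from $\pr^{-1}(O)$ onto $x(O)\times\Sph^{n-1}\times\{0\}$, and its last component is a defining function. After shrinking $O$, it is therefore a diffeomorphism from a neighbourhood of $\pr^{-1}(O)$ onto $x(O)\times\Sph^{n-1}\times[0,\varepsilon)$.

Consequently, $z$ induces a homeomorphism from a neighbourhood of $O$ in $Z$ onto the tube $\{\Re z\in x(O),\ |\Im z|<\varepsilon\}\subset\C^n$. In this chart, $b$ is the passage from polar to Cartesian coordinates in $\Im z$. In particular, flat forms define smooth forms on the tube that vanish to infinite order along $\R^n$.

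The $(1,0)$-forms $dz^k-(dz^k)^{0,1}$ thus extend smoothly to the tube, and they agree with $dz^k$ along $\R^n$. So the complex structure extends to a smooth almost complex structure for which $\R^n$ is totally real. It is integrable by continuity, and the Newlander--Nirenberg theorem provides holomorphic charts. The transition maps between such charts are continuous, and they are holomorphic outside a smooth submanifold of positive codimension. By Morera's theorem they are holomorphic.
\end{proof}

\section{A K\"ahler metric on the twistor space}

The form $\omega$ fails to be a K\"ahler form on $Z$ for two reasons: it is degenerate along the discs, and it is singular along $N$. We first find a potential for the singularity. Its role is that of the norm function in the theory of adapted complex structures, \cite{LS91}. We normalise $d^c$ by $dd^c=2i\partial\bar\partial$.

\begin{lem}\label{lem:pot}
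There is a defining function $\varrho\geq0$ for the boundary of $D$ such that the form
\[
\epsilon=\omega-dd^c\varrho
\]
is flat. In particular, $\epsilon$ is a smooth closed real $(1,1)$-form on $Z$ that vanishes at the points of $N$.
\end{lem}

\begin{proof}
Locally on $\Sigma$ we have $\lambda=dt+\eta$, where $t$ is arc length along the geodesics and $\eta$ is a real $1$-form on an open subset of $Q$, with $d\eta=-\omega$. Two choices of $t$ differ by a real function on $Q$. Hence the imaginary part of an almost holomorphic extension $\widehat t$ is well defined up to a flat function. It vanishes on $\Sigma$, where its $s$-derivative is $\partial t/\partial u>0$. Using a partition of unity, we obtain a defining function $\varrho$ that agrees with each $\Im\widehat t$ up to a flat function.

The Hilbert form vanishes on vertical vectors, so $L_at+\eta(A_a-\tau B_a)=0$ on $\Sigma$. By \eqref{ah}, the function $L_a\widehat t+\eta(A_a-\tau B_a)$ is flat. Thus the form $\varphi=d\widehat t+\eta$ has flat $(0,1)$-part. Modulo flat forms we have $\varphi-\overline\varphi\equiv2i\,d\varrho$, and comparison of the $(1,0)$-parts gives $\varphi\equiv2i\,\partial\varrho$. Therefore
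\[
\omega=-d\varphi\equiv-2i\,\bar\partial\partial\varrho=dd^c\varrho.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:kahler}
The twistor space $Z$ is a K\"ahler manifold.
\end{thm}

\begin{proof}
We first construct a smooth closed $(1,1)$-form that is positive near $N$ and along the discs.

Let $\nu$ be the squared distance to $N$ for a Hermitian metric on $Z$. As $N$ is totally real, $\nu$ is smooth and strictly plurisubharmonic near $N$. Also $\nu=O(\varrho^2)$. Choose $\delta_0>0$ such that
\[
\nu\leq\varrho/2\quad\text{and}\quad\epsilon+dd^c\nu>0\qquad\text{on }\{\varrho\leq\delta_0\}.
\]
The function $v_1=\nu-\varrho$ satisfies $\omega+dd^cv_1=\epsilon+dd^c\nu$. Since $\omega$ vanishes on the discs, $v_1$ is strictly subharmonic along them for $0<\varrho\leq\delta_0$. It is zero on $\Sigma$ and at most $-\delta_0/2$ on $\{\varrho=\delta_0\}$.

Choose also $v_2\in C^\infty(D)$, strictly subharmonic along the discs, with $-\delta_0/4<v_2<0$. To obtain it, glue the functions $|\tau-i|^2/|\tau+i|^2$ by a partition of unity on $Q$, then rescale and subtract a constant. We have $v_1>v_2$ near $\Sigma$ and $v_1<v_2$ near $\{\varrho=\delta_0\}$. Let $v$ be a regularised maximum of $v_1$ and $v_2$, \cite[Lemma I.5.18]{Dem}, extended by $v_2$ to $\{\varrho\geq\delta_0\}$. Then $v$ is smooth, it equals $v_1$ near $\Sigma$, and it is strictly subharmonic along the open discs. The form
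\[
\theta=\omega+dd^cv
\]
equals $\epsilon+dd^c\nu$ near $N$. So it is a smooth closed real $(1,1)$-form on $Z$, positive definite on some neighbourhood $\{\varrho\leq\delta_1\}$ of $N$. On $Z\setminus N$ it is positive on the kernel of the semi-positive form $\omega$. By compactness of $\{\varrho\geq\delta_1\}$, there is a constant $K>0$ with
\begin{equation}\label{pos}
\theta+K\omega>0\qquad\text{on }Z\setminus N.
\end{equation}

It remains to remove the singularity of $\omega$. For $0<\delta<\delta_1$, let $\chi$ be a smooth convex function on $[0,\infty)$ that is constant near $0$ and satisfies $\chi(r)=r$ for $r\geq\delta$. Then $0\leq\chi'\leq1$. The closed form $\omega_\delta=\epsilon+dd^c\chi(\varrho)$ is smooth on $Z$ and equals $\omega$ on $\{\varrho\geq\delta\}$. Moreover,
\[
\omega_\delta=\chi'\omega+\chi''\,d\varrho\wedge d^c\varrho+(1-\chi')\epsilon\ \geq\ (1-\chi')\epsilon.
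\]
Since $\epsilon$ vanishes on $N$ and $\theta$ is positive definite there, $\theta+K\omega_\delta$ is positive definite on $\{\varrho\leq\delta\}$ when $\delta$ is small. By \eqref{pos} it is positive definite everywhere, and so it is a K\"ahler form.
\end{proof}

\section{The global Beltrami Theorem}

Reversibility allows us to join the two discs that belong to the two orientations of a geodesic.

\begin{lem}\label{lem:curves}
There is an antiholomorphic involution $\sigma$ of $Z$ whose fixed point set is $N$. For each $q\in Q$ there is an embedded rational curve $C_q\subset Z$ that meets $N$ exactly in the geodesic $q$ and satisfies $c_1(Z)\cdot C_q=n+1$.
\end{lem}

\begin{proof}
The map $v\mapsto-v$ of $\Sigma$ preserves the vertical distribution. It covers the reversal of orientation $q\mapsto q^-$, which has no fixed points on $Q$. Along $\gamma_q(-t)$ we use the solutions $j_0(-t)$ and $-j_1(-t)$. In these trivialisations the map is $(q,\tau)\mapsto(q^-,-\tau)$. Its unique extension to $D$ that is antiholomorphic on the fibres is
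\[
\sigma(q,\tau)=(q^-,-\bar\tau).
\]
The conjugates of the fields $\sigma_*L_a$ depend holomorphically on the fibre coordinate and are vertical along $\Sigma$. As in Lemma \ref{lem:cx}, they are of type $(0,1)$. So $\sigma$ is antiholomorphic on $D\setminus\Sigma$. It induces a continuous involution of $Z$, with fixed point set $N$, which is antiholomorphic by Morera's theorem.

Define $C_q:\CP^1\to Z$ by $C_q(\tau)=b(q,\tau)$ on the closed upper half-plane and by $C_q(\tau)=\sigma(b(q,\bar\tau))$ on the lower one. This map is holomorphic, by the reflection principle. It embeds the two open half-planes as the open discs over $q$ and $q^-$, and it embeds the real circle as the geodesic $q$. Hence it is an embedding.

Differentiating with respect to $q$, we associate to each vector of $T_qQ$ a holomorphic section of the normal bundle of $C_q$. We extend this map complex linearly to $T_qQ\otimes\C$. The sections that vanish at $\tau$ are those associated to the span of the vectors $A_a-\tau B_a$, or of the vectors $B_a$ if $\tau=\infty$. For $\Im\tau>0$ this is the definition of the complex structure, and for $\Im\tau<0$ it follows by applying $\sigma$. On the real circle it holds because $T^{1,0}Z|_N=TN\otimes\C$ and the sections restrict to the normal Jacobi fields.

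By counting dimensions, these sections span the normal bundle at each point. So the normal bundle is the sum of $n-1$ copies of $\mathcal O^{2}/\mathcal O(-1)=\mathcal O(1)$. Therefore $c_1(Z)\cdot C_q=2+(n-1)$.
\end{proof}

We use the theorem of Kobayashi and Ochiai \cite{KO73} in the following form: a compact connected complex manifold $Z$ of dimension $n$, with a positive holomorphic line bundle $L$ such that $c_1(Z)=(n+1)c_1(L)$, is biholomorphic to $\CP^n$.

\begin{prop}\label{prop:RP}
There is a diffeomorphism $N\to\RP^n$ that maps the geodesics onto projective lines.
\end{prop}

\begin{proof}
We use integer coefficients. The disc bundle $D\to Q$ is oriented, so the Thom isomorphism gives
\[
H_k(Z,N)\cong H_k(D,\Sigma)\cong H_{k-2}(Q).
\]
Hence $H_1(Z,N)=0$, and $H_2(Z,N)\cong\Z$ is generated by the class $\Delta$ of any of the discs, with its complex orientation. Consider the exact sequence
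\[
H_2(N)\to H_2(Z)\to H_2(Z,N)\to H_1(N)\to H_1(Z)\to0.
\]
The boundary of $\Delta$ generates $H_1(N)=\Z_2$, and $H_2(N)$ is finite. So $H_1(Z)=0$, and $H_2(Z)$ modulo torsion is infinite cyclic, generated by any class that maps to $2\Delta$. The curve $C_q$ is such a class. It follows that $H^2(Z)=\Z h$, with $h\cdot C_q=1$. By Lemma \ref{lem:curves}, $c_1(Z)=(n+1)h$.

The class of the K\"ahler form of Theorem \ref{thm:kahler} is a positive multiple of $h$. Hence $h$ is the first Chern class of a positive line bundle, and $Z\cong\CP^n$. The curves $C_q$ have degree one, so they are complex lines.

An antiholomorphic involution of $\CP^n$ is induced by an antilinear map of $\C^{n+1}$ whose square is a real multiple of the identity. If the involution has a fixed point, then this multiple is positive. Thus $\sigma$ is complex conjugation in suitable homogeneous coordinates, and $N=\RP^n$. Each geodesic is a circle cut out of $\RP^n$ by a complex line, that is, a real projective line.
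\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main} \emph{(Global Beltrami Theorem)}
Let $F$ be a complete Finsler metric, with a pair of conjugate points, on a connected manifold $M$ of dimension $n\geq3$. The following conditions are equivalent:
\begin{itemize}
\item[i)] $F$ is geodesically reversible and has scalar flag curvature.
\item[ii)] $F$ is locally projectively flat.
\item[iii)] $M$ is closed and $F$ is projectively related to a Riemannian metric of constant curvature $1$.
\end{itemize}
\end{thm}

\begin{proof}
Central projection shows that iii) implies ii). A flat spray has reversible geodesics and vanishing Weyl tensor, so ii) implies i).

Assume i). By Lemmas \ref{lem:param} and \ref{lem:sym}, we may suppose that $F$ is reversible. We apply Proposition \ref{prop:refocus} to the universal cover $\widetilde M$. It is compact, so the deck group $\Gamma$ is finite. By Proposition \ref{prop:RP}, we can identify $\widetilde M$ with $\Sph^n$ in such a way that $\psi$ is the antipodal map and the geodesics are the great circles.

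The elements of $\Gamma$ are isometries, so they commute with $\psi$ and induce collineations of $\RP^n$. By the fundamental theorem of projective geometry, each of them has the form $x\mapsto Ax/|Ax|$, for a unique real matrix $A$ with $|\det A|=1$. These matrices form a finite group, which preserves some inner product on $\R^{n+1}$. We identify its unit sphere with $\Sph^n$ by radial projection. This gives a $\Gamma$-invariant Riemannian metric of curvature $1$ whose geodesics are the great circles. It descends to $M$ and is projectively related to $F$.
\end{proof}

The assumption on conjugate points follows from either a curvature condition or a topological one.

\begin{cor}\label{cor:pos}
Let $F$ be a complete reversible Finsler metric of scalar flag curvature $\kappa$, in dimension $n\geq3$. Assume one of the following:
\begin{itemize}
\item[i)] $\kappa\geq0$, and $\kappa$ is not identically zero;
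\item[ii)] the universal cover of $M$ is not homeomorphic to $\R^n$.
\end{itemize}
Then $M$ is closed and $F$ is projectively related to a Riemannian metric of constant curvature $1$.
\end{cor}

\begin{proof}
In case i), choose a geodesic with $\kappa(\gamma'(0))>0$. The solution of \eqref{jacobi} with $j(0)=1$ and $j'(0)=0$ has a strict local maximum at $0$, and it is concave as long as it is positive. So it has a zero on each side of $0$. In case ii) there are conjugate points as well, since otherwise $\exp_p$ would be a covering map, by the Cartan--Hadamard argument of \cite[Chapter 9]{BCS00}. Theorem \ref{thm:main} applies in both cases.
\end{proof}

Thus, up to diffeomorphism, the reversible metrics of scalar flag curvature on $\Sph^n$ are exactly the reversible metrics whose geodesics are the great circles. These are described by the integral formula of Busemann, Pogorelov and Szab\'o, \cite{P79, Sz86}, see \eqref{BP} below. By \cite[Theorem II]{AP21}, the geodesically reversible ones differ from them by exact $1$-forms.

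For constant curvature we obtain the answer to the question in \cite[\S1]{Br06}.

\begin{cor}\label{cor:bryant}
A geodesically reversible Finsler metric of constant flag curvature $1$ on $\Sph^n$, $n\geq3$, is isometric to a metric whose geodesics are the great circles.
\end{cor}

For such a metric the antipodal map shifts every unit speed geodesic by $\pi$, so it is an isometry. The metric therefore belongs to the finite-dimensional family that Bryant \cite{Br02} associates to the quadrics of $\CP^n$ without real points.

\section{Examples}

We now show that Theorem \ref{thm:main} has no local version and that it fails without reversibility. Both examples come from one construction. When $\beta$ is a constant multiple of $F_0$, the next proposition is the known result on Zermelo navigation by a Killing field, \cite{HM15, FM18}.

\begin{prop}\label{prop:nav}
Let $F_0$ have scalar flag curvature $\kappa_0$, and let $\beta$ be a Hamel function for its spray $S_0$. Let $X$ be a complete vector field whose flow $R_\alpha$ preserves $F_0$ and $\beta$. Assume that $\Theta(y)=y+\beta(y)X$ is a diffeomorphism of $T_0M$ and that $F=F_0\circ\Theta^{-1}$ is a Finsler metric. Then the unit speed geodesics of $F$ are the curves
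\[
c(t)=R_{\alpha(t)}\gamma(t),\qquad\alpha'=\beta(\gamma'),
\]
where $\gamma$ is a unit speed geodesic of $F_0$. The metric $F$ has scalar flag curvature $\kappa$, and $\kappa(c')=\kappa_0(\gamma')$.
\end{prop}

\begin{proof}
Let $\lambda=d_JF$, $\lambda_0=d_JF_0$ and $\mu=d_J\beta$, and let $\widehat X$ be the complete lift of $X$. The functions $I_0=\lambda_0(\widehat X)$ and $I=\mu(\widehat X)$ satisfy $i_{\widehat X}d\lambda_0=-dI_0$ and $i_{\widehat X}d\mu=-dI$. So they are first integrals of $S_0$ and of $\widehat X$. The fibre derivative of $\Theta$ is $\operatorname{Id}+\mu\otimes X$, with determinant $1+I\neq0$. Differentiating $F\circ\Theta=F_0$ along the fibres, we obtain
\[
\Theta^*\lambda=\lambda_0-k\mu,\qquad k=\frac{I_0}{1+I}.
\]
For the vector field $\Xi=S_0+\beta\widehat X$ we then have
\[
i_\Xi\,d\Theta^*\lambda=\beta\bigl(-dI_0+k\,dI+(1+I)\,dk\bigr)=0.
\]
So $\Theta_*\Xi$ is a spray that preserves $F$ and lies in the kernel of $d\lambda$. It is the geodesic spray of $F$, and this gives the stated geodesics.

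Let $Y$ be a normal Jacobi field along $\gamma$. Since $\beta$ is a Hamel function, the first variation of $\int_0^t\beta(\gamma')$ in the direction $Y$ is $\mu(Y(t))-\mu(Y(0))$. Varying $\alpha(0)$ at the rate $\mu(Y(0))$, we see that
\[
TY=dR_\alpha\bigl(Y+\mu(Y)X\bigr)
\]
is a Jacobi field along $c$. At each time, $T$ is a linear isomorphism with $\lambda\circ T=\lambda_0$, so it identifies the normal spaces. Let $e$ be a parallel normal field along $\gamma$ and put $\tilde e=Te$. Then $j\tilde e$ is a Jacobi field for every solution of $j''+\kappa_0j=0$, that is,
\[
2j'\,\nabla\tilde e+j\left(\nabla^2\tilde e+\Phi\tilde e-\kappa_0\tilde e\right)=0.
\]
The values of $j$ and $j'$ at any given time are arbitrary. Hence $\nabla\tilde e=0$ and $\Phi\tilde e=\kappa_0\tilde e$.
\end{proof}

\subsection{A reversible metric of constant curvature that is not projectively flat}

Let $F_0$ be the round metric, written on $\R^n$ by central projection, and let
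\[
X=x^1\frac{\partial}{\partial x^2}-x^2\frac{\partial}{\partial x^1},\qquad\beta(y)=\frac{(y^3)^3}{|y|^2}.
\]
The geodesics of $F_0$ are straight lines and $\beta$ does not depend on $x$, so $\beta$ is a Hamel function. Since $X(0)=0$, Proposition \ref{prop:nav} applies on a small ball centred at the origin. It gives a metric $F$ of constant flag curvature $1$, which is reversible because $\beta$ is odd.

Up to parametrisation, the geodesics through the origin are $c(t)=R_{t\beta(y)}(ty)$. They satisfy $c'(0)=y$ and
\[
y^1(c^2)''(0)-y^2(c^1)''(0)=2\beta(y)\left((y^1)^2+(y^2)^2\right).
\]
For a locally projectively flat metric the left hand side is a cubic polynomial in $y$, in any coordinates. The right hand side is not a polynomial. Hence $F$ is not projectively flat near the origin.

\subsection{Projective classes without metrics of constant curvature}

Let $m$ be a smooth, positive and even function on $\Sph^n\subset\R^{n+1}$, with integral $\pi$. The formula
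\begin{equation}\label{BP}
F_0(x,y)=\int_{\Sph^n\cap x^\perp}|\langle w,y\rangle|\,m(w)\,dw
\end{equation}
defines a reversible Finsler metric whose geodesics are the great circles, \cite{P79, Sz86}. The length of a curve is the integral over $\Sph^n$, with density $m(w)$, of the number of its intersections with $w^\perp$. In particular, the unit speed geodesics satisfy $\gamma(t+\pi)=-\gamma(t)$.

Let $R_\alpha$ be the rotation by the angle $\alpha$ in the plane of the first two coordinates, and let $X$ be its generator. Fix an irrational number $a\in(0,1)$ and a number $0<\varepsilon<a/42$. We choose $m$ invariant under the rotations $R_\alpha$, and such that its integral over each of the two regions
\begin{equation}\label{regions}
1<\frac{|w_3|}{\sqrt{w_1^2+w_2^2}}<1+\varepsilon,\qquad 3<\frac{|w_3|}{\sqrt{w_1^2+w_2^2}}<3+\varepsilon
\end{equation}
is at least $\pi/3$. An orbit of $X$ meets almost every hyperplane at most twice, so $F_0(X)\leq1$. Translating the unit balls of $F_0$ by $aX$ therefore gives a Finsler metric $F$. It is the metric of Proposition \ref{prop:nav} for $\beta=aF_0$.

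\begin{thm}\label{thm:counter}
For every $n\geq3$, the metric $F$ on $\Sph^n$ has scalar flag curvature, and it is not projectively related to any Finsler metric of constant flag curvature.
\end{thm}

\begin{proof}
By Proposition \ref{prop:nav}, $F$ has scalar flag curvature, its geodesics are the curves $c(t)=R_{at}\gamma(t)$, and equation \eqref{jacobi} is the same along $c$ and $\gamma$. By Lemma \ref{lem:param}, applied to $F_0$ and the round metric, the first conjugate point of any point $x$ is $-R_{a\pi}x$.

Suppose that $\widetilde F$ has constant curvature and is projectively related to $F$. It has conjugate points, so we may assume that its curvature is $1$. The map $-R_{a\pi}$ shifts each unit speed geodesic of $\widetilde F$ by $\pi$, hence it is an isometry. As $a$ is irrational, all rotations $R_\alpha$ are isometries of $\widetilde F$.

We work on the two-dimensional hemisphere of points
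\[
(\sin r\cos\alpha,\ \sin r\sin\alpha,\ \cos r,\ 0,\dots,0),\qquad0\leq r<\pi/2,
\]
and we label its parallels by $\xi=\tan r$. Let $p(\xi)$ and $\tilde p(\xi)$ be the values of $F_0(X)$ and $\widetilde F(X)$ on the parallel $\xi$, and put
\[
G=\tilde p\,(1+ap).
\]
We will derive incompatible upper and lower bounds for $G'/G$.

Fix $\rho>0$. For $0<\xi<\rho$, let $\gamma$ be the arc of a great circle that is tangent to $X$ on the parallel $\xi$ and has both ends on the parallel $\rho$. The longitude increases along $\gamma$ by $2\vartheta$, where $\xi=\rho\cos\vartheta$. Let $l(\vartheta)$ be the $F_0$-length of $\gamma$. Let $c$ be the corresponding geodesic of $F$, and $\tilde l(\vartheta)$ its $\widetilde F$-length. The longitude increases along $c$ by $2\vartheta+al$.

By Noether's theorem, $d_JF_0(\widehat X)$ is constant along $\gamma$ and $d_J\widetilde F(\widehat X)$ is constant along $c$. Evaluating at the point of tangency, we find that these constants are $p(\xi)$ and $\tilde p(\xi)$. By convexity, $d_J\widetilde F(\widehat X)\leq\widetilde F(X)$. At an end of $c$ this gives $\tilde p(\xi)\leq\tilde p(\rho)$. So $\tilde p$ is non-decreasing, and
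\begin{equation}\label{lower}
\frac{G'}{G}\geq\frac{ap'}{1+ap}.
\end{equation}

The first variation formula gives $dl=2p\,d\vartheta$ and $d\tilde l=\tilde p\,(2\,d\vartheta+a\,dl)=2G\,d\vartheta$. For $\vartheta\to0$ the arc shrinks to a point, and for $\vartheta\to\pi/2$ it tends to an arc of meridian through the pole. Therefore
\begin{equation}\label{abel}
\tilde l(\pi/2)=2\int_0^{\pi/2}G(\rho\cos\vartheta)\,d\vartheta.
\end{equation}

Along the meridian, the signed function $\xi=\tan r$ is a projective parameter of the round metric. By Lemma \ref{lem:param} and Proposition \ref{prop:nav}, it is also a projective parameter on the corresponding geodesic of $\widetilde F$. If $\tilde t$ is the $\widetilde F$-arc length, then $\tan\tilde t$ is a M\"obius function of $\xi$. This means that
\[
d\tilde t=\Re\frac{d\xi}{k+i\xi}
\]
for a constant $k\in\C$ with $\Re k>0$. With the principal square root, we have the identity
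\[
\int_{-\rho}^{\rho}\frac{d\xi}{k+i\xi}=2\int_0^{\pi/2}\frac{\rho\cos\vartheta\,d\vartheta}{\sqrt{\rho^2\cos^2\vartheta+k^2}}.
\]
Indeed, both sides are holomorphic for $\Re k>0$, and they equal $2\arctan(\rho/k)$ for $k>0$. The Abel transform in \eqref{abel} is injective on continuous functions, and $\rho$ is arbitrary. We conclude that
\[
G(\xi)=\Re\zeta^{-1/2},\qquad\zeta=1+k^2/\xi^2\notin(-\infty,0].
\]
Since $\xi\,d\zeta/d\xi=-2(\zeta-1)$, it follows that
\begin{equation}\label{upper}
\frac{\xi G'}{G}=1-\frac{\Re\zeta^{-3/2}}{\Re\zeta^{-1/2}}=1+\frac{1-2\cos(\arg\zeta)}{|\zeta|}\leq1+\frac{3}{|\zeta|}.
\end{equation}

Counting the intersections of the parallel $\xi$ with hyperplanes, we find that $\pi p(\xi)$ is the integral of $m$ over the set $|w_3|<\xi\sqrt{w_1^2+w_2^2}$. By \eqref{regions} and the mean value theorem, $p'\geq1/(3\varepsilon)$ at a point $\xi_1\in(1,1+\varepsilon)$ and at a point $\xi_2\in(3,3+\varepsilon)$. At both points, \eqref{lower} gives
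\[
\frac{\xi G'}{G}\geq\frac{a}{6\varepsilon}>7.
\]
By \eqref{upper}, we have $|\zeta|<1/2$ at both points. At $\xi_1$ this implies $|k|^2<3\xi_1^2/2<2$, while at $\xi_2$ it implies $|k|^2>\xi_2^2/2>4$. This contradiction proves the theorem.
\end{proof}

\end{document}
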